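# A near-optimal time–space tradeoff for kernel density estimation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $S\ge1$ we give a data structure for relative-error Gaussian kernel density estimation with space about $\mu^{-S}$ and query time about $\mu^{-1/(16S-3)}$, where $\mu$ is the smallest density of interest. At space $1/\mu$, the query exponent drops from $0.173$ to $1/13<0.077$. With polynomial space it can be made arbitrarily small. We also show that improving our exponent by a factor of $1.08$, at any $S$, would beat the optimal hashing-based tradeoff for near neighbor search. The gap to this barrier vanishes as $S\to\infty$.

## 1. Introduction

We are given points $p_1,\dots,p_n\in\mathbb R^d$, weights $w_i>0$ summing to $1$, and parameters $\varepsilon,\mu\in(0,1/2]$. The density at a query $q$ is
$$\mu_q=\sum_i w_i\,e^{-f(\|p_i-q\|^2)},$$
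where $f$ is a concave increasing bijection of $[0,\infty)$. The main case is the Gaussian kernel, $f(y)=y$. The exponential and rational quadratic kernels also have this form.

Put $\mu_+=\max\{\mu,\mu_q\}$. *Kernel density estimation* (KDE) asks for a data structure that returns $\mu_q\pm\varepsilon\mu_+$.

Let $Q^*(S)$ be the infimum of those $Q$ for which Gaussian KDE with constant $\varepsilon$ can be solved in space $\mathrm{poly}(d)\,\mu^{-S-\delta}$ and query time $\mathrm{poly}(d)\,\mu^{-Q-\delta}$, for every $\delta>0$. The problem we address is to determine $Q^*(S)$, and in particular whether it tends to $0$.

### Previous results

- Uniform sampling gives query exponent $1$.
- Charikar and Siminelakis [CS] obtained exponent $1/2$. Backurs, Indyk and Wagner [BIW] reduced the space of that method to $1/\mu$.
- Charikar, Kapralov, Nouri and Siminelakis [CKNS] proved $Q^*(1)\le0.173$, and obtained exponent $0.1$ for the exponential kernel. To my knowledge $0.173$ is still the best bound at $S=1$; see also [SSX].
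- Kapralov et al. [K+] gave the first time–space tradeoff. It has exponent about $0.1865$ at $S=1$ and reaches about $0.05$ at $S\approx4.15$. (I quote these figures from memory.)

### New results

We work in the real RAM, with uniform and Gaussian sampling and unit-cost evaluation of $f$ and $f^{-1}$.

**Theorem 1.** Fix $S\ge1$ and $\delta>0$, and let $Q=1/(16S-3)$. There is a KDE data structure with expected space
$$O\big(d\,\varepsilon^{-2}\log(1/\varepsilon)\,\mu^{-S-\delta}\big).$$
Its expected construction time is $O(nd)$ plus the same bound. For each fixed $q$, with probability at least $0.9$, it returns $\mu_q\pm\varepsilon\mu_+$ in time
$$O\big(d\,\varepsilon^{-2}\log(1/\varepsilon)\,\mu_+^{-Q-\delta}\big).$$

For the converse, consider *planted near neighbor search with gap $G$*. One of $n$ data points is within squared distance $r^2$ of the query, all others are at squared distance at least $Gr^2$, and we must find the near point. Andoni, Laarhoven, Razenshteyn and Waingarten [ALRW] achieve space $n^{1+\rho_u+o(1)}$ and query time $n^{\rho_q+o(1)}$ whenever
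$$G\sqrt{\rho_q}+(G-1)\sqrt{\rho_u}\ \ge\ \sqrt{2G-1}.\tag{1}$$
They also prove that (1) is necessary on random planted instances for *list-of-points* data structures, their model of hashing and filtering.

**Theorem 2.** For $S\ge1$, let $\alpha\in(0,1/3]$ solve $S=(1+3\alpha^2)/(4\alpha)$, and put $Q_0(S)=\alpha(1-\alpha^2)/4$. If $Q^*(S)<Q_0(S)$, then planted near neighbor search has a data structure violating (1), with $G=1/(1-\alpha)$ and $\rho_u\ge2$. The ratio of $1/(16S-3)$ to $Q_0(S)$ is less than $1.08$ for every $S\ge 1$, and tends to $1$ as $S\to\infty$.

| Space exponent $S$ | Previous query exponent | Theorem 1 | Barrier $Q_0(S)$ |
|---|---|---|---|
| $1$ | $0.173$ | $1/13\approx0.0769$ | $2/27\approx0.0741$ |
| $4.15$ | about $0.05$ | $0.0158$ | $0.0152$ |
| $S\to\infty$ | about $0.05$ | $\sim 1/(16S)$ | $\sim 1/(16S)$ |

Thus $Q^*(S)\to0$ unconditionally. Unless (1) can be beaten at cubic or larger space, $Q^*(S)=(1+o(1))/(16S)$, and no fixed polynomial space gives query time $\mu^{-o(1)}$.

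The lower bound is conditional, and a gap of at most 8% remains for finite $S$. The list-of-points model does not formally cover data-dependent structures, including that of [ALRW] and ours. Function inversion beats (1) at near-linear space [McC], but I know of no improvement for $\rho_u\ge2$.

**Corollary 3.** Let $K$ be the Gaussian kernel matrix of $n$ points, and let $y$ be a nonnegative vector. In expected time $O(d\,n^{1.071}\varepsilon^{-2}\log(1/\varepsilon))$ one can compute, with high probability, a vector $Ky+e$ with $e\ge0$ and $\|e\|_2\le\varepsilon\|Ky\|_2$.

The previous bound was about $d\,n^{1.173}\varepsilon^{-2.173}$ [SSX].

### Ideas and credit

We start from the idea of Zharkov, Singal, Padaki and Andoni [ZSPA], developed for attention. The random scale in priority sampling [DLT] can be attached to each point as a fixed height. The sample for any query is then the answer to a search problem, which can be split into buckets by height.

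For KDE, each bucket gives a range reporting problem in which we may pay for every non-reported point in proportion to its kernel value. This is close to the density-constrained search of [CKNS]. Spending the spare space of small buckets on asymmetric filters is the idea of [K+].

Our search structure uses Gaussian filters and recentering of dense clusters, as in [ALRW]. The new part is the choice of filters and their analysis. We tune every filter to have the same space cost and the same query cost, whatever the local geometry. Its effect then depends on one angle. At small angles it removes most of the points. At large angles it removes points in proportion to their kernel decay. Both rates are convex in the tangent of half the angle, so Jensen's inequality shows that one of them suffices along every path. This replaces the density evolution and the linear program of [CKNS].

## 2. From priority sampling to range reporting

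For $0<A<B$, $\sigma\in[-1,1]$ and $t>0$, define
$$h(t)=\frac{B+A}{2t}-\frac{(B-A)t}{2},\qquad D(t)=A(B+\sigma A)\big(\sqrt{1-\sigma}+t\sqrt{1+\sigma}\big)^2 .$$
The function $h$ is convex and decreasing. The function $D$ is convex and nondecreasing.

Call $(A,B)$ *feasible for* $s\in[0,1)$ if $0<A<B$ and there are $\sigma$ and $t_0>0$ with
$$h(t_0)\ge\sqrt s\qquad\text{and}\qquad D(t_0)\ge1-s .$$

**Theorem 4 (range reporting).** Fix $s\in[0,1)$, a pair $(A,B)$ feasible for $s$, and $\delta>0$. Put $x=1-s$. For every integer $L\ge1$ and every multiset $P\subset\mathbb R^d$ with $|P|\le e^{sL}$, one can build a structure in expected time and space $O(d\,e^{(s+B^2+\delta)L})$ with the following properties for each fixed $q$.

1. Each $p\in P$ with $\|p-q\|^2\le x$ is reported with probability at least $1/2$.
2. The expected query time is $O\big(d\,e^{(A^2+\delta)L}(1+\Psi)\big)$, where
$$\Psi=\sum_{p\in P}\min\{1,\ e^{(x-\|p-q\|^2)L}\}.$$

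**Lemma 5.** For all $S\ge1$ and $s\in[0,1)$, some pair $(A,B)$ feasible for $s$ has $s+B^2=S$ and $A^2\le1/(16S-3)$.

These are proved in Sections 3 and 4.

### Proof of Theorem 1

**The estimator.** Let $k=\lceil400/\varepsilon^2\rceil$ and $L_{\max}=\lceil\ln(1/\mu)\rceil$. Draw independent uniform $u_i\in(0,1]$, and give point $i$ the height $\ell_i=\ln(u_i/(kw_i))$. Note that $\Pr[\ell_i\le a]\le kw_ie^a$.

For a query $q$, write $f_i=f(\|p_i-q\|^2)$ and $\kappa_i=w_ie^{-f_i}$. The priority of point $i$ is $\kappa_i/u_i$. For $L=1,\dots,L_{\max}$, put $\lambda_L=e^{-L}/k$ and
$$I_L=\{i:\kappa_i/u_i\ge\lambda_L\}=\{i:f_i+\ell_i\le L\},\qquad Z_L=\sum_{i\in I_L}\max\{\kappa_i,\lambda_L\}.$$
The query algorithm computes $Z_1,Z_2,\dots$ and returns the first $Z_L$ that is at least $e^{-L}$. If there is none, it returns $Z_{L_{\max}}$.

The events $i\in I_L$ are independent and have probabilities $\min\{1,\kappa_i/\lambda_L\}$. Hence $\mathbb EZ_L=\mu_q$ and $\operatorname{Var}Z_L\le\lambda_L\mu_q$. By Chebyshev's inequality, the bounds
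$$|Z_L-\mu_q|\le\tfrac\varepsilon2\max\{\mu_q,e^{-L}\}\quad\text{for all }L\tag{2}$$
fail with probability at most
$$\frac4{k\varepsilon^2}\sum_L\min\{\mu_qe^L,(\mu_qe^L)^{-1}\}\le\frac{13}{k\varepsilon^2}<\frac1{30}.$$

Assume (2). If $Z_L\ge e^{-L}$, then $\mu_q\ge e^{-L}/2$, so the error is at most $\varepsilon\mu_q$. At $L=L_{\max}$ the error is at most $\varepsilon\mu_+$. Also, $\mu_q\ge2e^{-L}$ implies $Z_L\ge e^{-L}$. So the algorithm stops by level
$$L^*=\min\{L_{\max},\lceil\ln(2/\mu_q)\rceil\},\qquad\text{and}\qquad e^{L^*}\le2e/\mu_+ .$$

**Retrieving $I_L$.** Discard all points with $\ell_i>L_{\max}$. In expectation at most $k$ points have $\ell_i\le0$, and we scan these directly.

Let $N=\lceil2/\delta\rceil$. For each $L$ and each $s\in\{0,1/N,\dots,1-1/N\}$, form the bucket
$$P_{L,s}=\{i: sL<\ell_i\le(s+1/N)L\}.$$
Split it into as few groups of size at most $\lfloor e^{sL}\rfloor$ as possible. The expected number of groups is $O(ke^{L/N})$.

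Put $x=1-s$ and $y_0=f^{-1}(xL)$. Every member of $I_L\cap P_{L,s}$ is within squared distance $y_0$ of $q$. Rescale the bucket so that squared distance $y_0$ becomes $x$. On each group build $\lceil\log_2(270k)\rceil$ independent copies of the structure of Theorem 4, using the pair from Lemma 5 and slack $\delta/2$. Summing over $L$ and $s$ gives the claimed space and construction time.

To compute $Z_L$, query all structures of level $L$ and keep the distinct reported points that belong to $I_L$. We have
$$\sum_{L\le L^*}\mathbb E|I_L|\le\sum_{L\le L^*}ke^L\mu_q\le9k.$$
So the probability of missing any required point up to level $L^*$ is at most $1/30$.

**Query time.** A point at original squared distance $y\ge y_0$ has rescaled squared distance $y'$ with $y'L=f(y_0)y/y_0\ge f(y)$, by concavity. Hence point $i$ contributes at most $e^{xL-f_i}$ to $\Psi$. This also holds for $y<y_0$, because then $e^{xL-f_i}\ge1$.

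For $L\le L^*$, the expected sum of $\Psi$ over the groups of a bucket is therefore at most
$$\sum_i kw_ie^{(s+1/N)L}\,e^{xL-f_i}=ke^{L/N}e^L\mu_q=O(ke^{L/N}).$$
Running all levels up to $L^*$ takes expected time $O(dk\log k\cdot e^{(Q+\delta)L^*})$. By Markov's inequality, the time exceeds $30$ times its expectation with probability at most $1/30$. The three failure probabilities sum to at most $0.1$. ∎

## 3. Proof of Theorem 4

Multiplying $A$ and $B$ by a factor slightly above $1$, we may assume $D(t_0)>x$. Choose a small $\eta\in(0,1/4]$ such that
$$\bar x:=x+3\eta\le D(t_0).$$
We prove the theorem with $\delta$ replaced by an absolute constant times $\eta$, which suffices. Multiplicative constants may depend on $s,A,B,\eta$, but not on $L$ or $d$. Put $R=2e/\eta$.

### 3.1 Filters

For a center $c$ and a point $p$, let $[p]_c$ be the least positive multiple of $\eta$ that is at least $\|p-c\|^2$. A *type* is a pair $\tau=(i,j)$ of positive multiples of $\eta$, each at most $(R+1)^2+\eta$, with $(\sqrt i-\sqrt j)^2<\bar x$. There are $O(1)$ types.

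Given a type, let $z\ge0$ be the least number such that, with $r=\sqrt{i+z^2}$ and $\rho=\sqrt{j+z^2}$,
$$\gamma:=\frac{r^2+\rho^2-\bar x}{2r\rho}\ge-\frac AB .$$
Such a $z$ exists because $\gamma\to1$ as $z\to\infty$. If $z=0$ then $\gamma<1$, and if $z>0$ then $\gamma=-A/B$. So $\vartheta=\arccos\gamma$ lies in $(0,\pi)$. Define
$$t_\tau=\tan\frac\vartheta2,\qquad h_\tau=\frac{A+B\gamma}{\sin\vartheta}=h(t_\tau)\ge0,\qquad \tilde h_\tau=\frac{B+A\gamma}{\sin\vartheta}>0 .$$

Take planar unit vectors $e_1,e_2$ at angle $\vartheta$, and let $\theta=(Ae_1+Be_2)/\sin\vartheta$. Then $\langle\theta,e_1\rangle=h_\tau$ and $\langle\theta,e_2\rangle=\tilde h_\tau$, and
$$C_\tau:=\|\theta\|^2=h_\tau^2+B^2=\tilde h_\tau^2+A^2.\tag{3}$$

Now fix the constants, in this order:
$$C=\max_\tau C_\tau,\quad \xi=\frac{\eta^2}{2C},\quad \zeta=\frac{\xi^2}{2(R+1)^2},\quad J=\Big\lceil\frac{R^4}{\zeta^2}\Big\rceil,\quad T=\Big\lceil\frac{2C(J+1)}\eta\Big\rceil .$$
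If $L<T$, then $|P|=O(1)$ and we scan $P$. Otherwise put $\Lambda=L/T\ge1$ and $M=\lceil e^{2C\Lambda}\rceil$. Then $M^{J+1}=O(e^{\eta L})$.

A *filter bank* of type $\tau$ at center $c$ consists of $\lceil e^{C_\tau\Lambda}\rceil$ independent vectors $g\sim N(0,I_{d+3}/(2\Lambda))$. For a data point with $[p]_c=i$ and a query with $[q]_c=j$, pad as in [NS] to obtain the unit vectors
$$\hat p=\tfrac1r\big(p-c,\ z,\ \sqrt{i-\|p-c\|^2},\ 0\big),\qquad \hat q=\tfrac1\rho\big(q-c,\ z,\ 0,\ \sqrt{j-\|q-c\|^2}\big).$$
We say that $g$ *accepts* $p$ if $\langle g,\hat p\rangle\ge h_\tau$, and *accepts* $q$ if $\langle g,\hat q\rangle\ge\tilde h_\tau$.

Write $y=\|p-q\|^2$. Then
$$\gamma-\langle\hat p,\hat q\rangle=\frac{\|r\hat p-\rho\hat q\|^2-\bar x}{2r\rho},\qquad y\le\|r\hat p-\rho\hat q\|^2\le y+2\eta.\tag{4}$$

**Lemma 6.** Let $E$ be the expected number of vectors in the bank that accept both $p$ and $q$.

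- **(a)** In expectation, at most $2e^{B^2\Lambda}$ vectors accept $p$, and at most $2e^{A^2\Lambda}$ accept $q$.
- **(b)** If $\langle p-c,q-c\rangle\le\xi$, then $E\le2\exp\big(\Lambda(A^2-h(t_\tau)^2+\eta)\big)$.
- **(c)** Always, $E\le2\exp\big(\Lambda(A^2-D(t_\tau)(y-\bar x)_+/\bar x)\big)$.
- **(d)** If $y\le x$, then some vector accepts both with probability $\Omega(1/\Lambda)$.

*Proof.* We use the identity $\mathbb Ee^{2\Lambda\langle g,v\rangle}=e^{\Lambda\|v\|^2}$. By Markov's inequality, a single $g$ accepts $p$ with probability at most $e^{-\Lambda h_\tau^2}$, and accepts $q$ with probability at most $e^{-\Lambda\tilde h_\tau^2}$. With (3), this gives (a).

In the same way, for any $a,b\ge0$,
$$\begin{aligned}E&\le2\exp\Big(\Lambda\big(C_\tau+\|a\hat p+b\hat q\|^2-2ah_\tau-2b\tilde h_\tau\big)\Big)\\&=2\exp\Big(\Lambda\big(\|\theta-ae_1-be_2\|^2-2ab(\gamma-\langle\hat p,\hat q\rangle)\big)\Big).\end{aligned}\tag{5}$$

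(b) If $z>0$, then $h_\tau=0$ and (a) applies. If $z=0$, then $\langle\hat p,\hat q\rangle\le\xi/\eta$. Take $a=h_\tau$ and $b=\tilde h_\tau$ in the first line of (5). The coefficient of $\Lambda$ becomes
$$A^2-h_\tau^2+2h_\tau\tilde h_\tau\langle\hat p,\hat q\rangle\le A^2-h_\tau^2+2C\xi/\eta=A^2-h_\tau^2+\eta .$$

(c) By (a), we may assume $y\ge\bar x$. Let $\phi=\arcsin\sigma$, and take
$$a=\frac{A(1+\sin(\vartheta-\phi))}{\sin\vartheta},\qquad b=\frac{B+\sigma A}{\sin\vartheta}.$$
Then $ae_1+be_2-\theta$ equals $A$ times the unit vector $(\sin(\vartheta-\phi)\,e_1+\sin\phi\,e_2)/\sin\vartheta$. So the first term in the second line of (5) is $A^2$.

Since $\bar x=r^2+\rho^2-2r\rho\gamma\ge2r\rho(1-\gamma)$, equation (4) gives
$$\gamma-\langle\hat p,\hat q\rangle\ge(1-\gamma)(y-\bar x)/\bar x.$$
Finally, with $t=t_\tau$, the half-angle formulas give
$$2ab(1-\gamma)=A(B+\sigma A)\big(1+t^2+2t\sqrt{1-\sigma^2}-(1-t^2)\sigma\big)=D(t).$$

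(d) By (4), the angle between $\hat p$ and $\hat q$ is at most $\vartheta$. The angles from $\theta$ to $e_1$ and to $e_2$ sum to $\vartheta$. So a plane containing $\hat p,\hat q$ contains a vector $\theta'$ of length $\sqrt{C_\tau}$ whose angles to $\hat p$ and $\hat q$ are at most those two angles, respectively. This $\theta'$ meets both thresholds. So does every $g$ whose projection to the plane lies in
$$\theta'+\{v:\langle v,\hat p\rangle\ge0,\ \langle v,\hat q\rangle\ge0,\ \|v\|\le1/\Lambda\}.$$
This sector has area at least $(\pi-\vartheta)/(2\Lambda^2)$. The density of the projection on it is at least $(\Lambda/\pi)e^{-\Lambda(\sqrt{C_\tau}+1/\Lambda)^2}$. Each $g$ therefore succeeds with probability $\Omega(e^{-C_\tau\Lambda}/\Lambda)$, and (d) follows by independence. ∎

### 3.2 Recentering

Let $X$ be a nonempty set of points within distance $R$ of $c$. The procedure $\mathrm{Split}(X,c)$ works as follows.

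1. Draw pivots $v_1,\dots,v_M$ independently and uniformly from $X$.
2. Put $p\in X$ in $X_l$ for the least $l$ with $\langle p-c,v_l-c\rangle\ge\zeta$. If there is no such $l$, put $p$ in $X_0$.
3. If $X_0$ is nonempty, output the *cell* $(X_0,c)$.
4. For each nonempty $X_l$ with $l\ge1$, call $\mathrm{Split}(X_l,c_l)$, where $c_l=c+(\zeta/R^2)(v_l-c)$.

We call the passage from $c$ to $c_l$ a *move*. For $p\in X_l$, expanding the square gives
$$\|p-c_l\|^2\le\|p-c\|^2-\zeta^2/R^2.\tag{6}$$
So points stay within distance $R$ of their centers, and each point undergoes at most $J$ moves. The cells partition $X$, and the running time is $O(dM|X|)$.

Fix $q$. Call $p$ *exceptional* if the center $c'$ of its cell satisfies $\|q-c'\|\le R+1$ and $\langle p-c',q-c'\rangle>\xi$.

**Lemma 7.** The expected number of exceptional points is $O(e^{-C\Lambda}|X|)$.

*Proof.* Consider a single call, with input $(X,c)$. Let $\deg p$ count the points $p'\in X$ with $\langle p-c,p'-c\rangle\ge\zeta$, and let $\Delta=\sum_{p\in X_0}\deg p$. Then
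$$\mathbb E\Delta=\sum_{p\in X}\deg p\,\Big(1-\frac{\deg p}{|X|}\Big)^M\le\frac{|X|^2}M .$$
Let $Y$ be the set of exceptional points in $X_0$. Projecting onto $q-c$ shows that $\|\sum_{p\in Y}(p-c)\|\ge\xi|Y|/(R+1)$. Hence
$$2\zeta|Y|^2\le\sum_{p,p'\in Y}\langle p-c,p'-c\rangle\le\zeta|Y|^2+R^2\Delta .$$
It follows that $\mathbb E|Y|\le R|X|/\sqrt{\zeta M}$. Sum this bound over the recursive calls. Each point takes part in at most $J+1$ calls, and $\sqrt M\ge e^{C\Lambda}$. ∎

### 3.3 The structure

**Roots.** Following [DIIM], hash a point $p$ to $(\lfloor\eta\langle g_l,p\rangle+b_l\rfloor)_{l\le L}$, where the $g_l$ are standard Gaussian and the $b_l$ are uniform in $[0,1)$. Two points at distance $a$ agree in a given coordinate with probability between $1-\eta a$ and $1/(\eta a)$. Therefore:

- points within distance $1$ collide with probability at least $e^{-2\eta L}$;
- points at distance at least $R/2$ collide with probability at most $e^{-L}\le1/|P|$.

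Process each hash class in order. A point joins the first existing center within distance $R$, or else becomes a new center. Each resulting pair (point set, center) is a *root*.

Centers in one class are more than $R$ apart, so at most one of them is within $R/2$ of any given point. The class of any fixed point thus contains at most $2$ roots in expectation. In particular, the roots are built in expected time $O(d|P|\,\mathrm{poly}(L))$.

**Trees.** A node is a pair $(X,c)$. Roots have depth $0$. Nodes of depth $T$ are leaves and store their points.

At any other node, run $\mathrm{Split}(X,c)$. For each resulting cell $(X',c')$ and each type $\tau=(i,j)$, draw a fresh filter bank at $c'$. Each vector $g$ in the bank defines the child
$$\big(\{p\in X':[p]_{c'}=i,\ g\text{ accepts }p\},\ c'\big),$$
which we label with $\tau$. Empty children are dropped. Children inherit the center of their cell, so by (6) there are at most $J$ moves on an entire root-to-leaf path.

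**Queries.** The query visits the roots in its hash class. At a visited internal node, it examines every cell $(X',c')$ with $\|q-c'\|\le R+1$. For each type $(i,j)$ with $j=[q]_{c'}$, it visits the children whose vectors accept $q$. At a leaf it scans the points and reports those within squared distance $x$.

### 3.4 Analysis

**Space and construction time.** By Lemma 6(a), each point has $O(e^{lB^2\Lambda})$ expected copies at depth $l\le T$. Processing a node $(X,c)$ costs $O(dM|X|)$. The expected total is $O(d\,e^{(s+B^2+\eta)L})$.

**Success probability.** Suppose $\|p-q\|^2\le x\le1$. The root containing $p$ is visited with probability at least $e^{-2\eta L}$.

Suppose a visited internal node contains $p$, and let $c'$ be the center of the cell of $p$. Then $\|q-c'\|\le R+1$. The pair $(i,j)=([p]_{c'},[q]_{c'})$ is a type: the padded vectors with $z=0$, before normalization, have lengths $\sqrt i$ and $\sqrt j$ and squared distance at most $x+2\eta<\bar x$. By Lemma 6(d), some visited child contains $p$ with probability $\Omega(1/\Lambda)$.

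Since $T$ is constant, $p$ is reported with probability $\Omega(e^{-2\eta L}L^{-T})=\Omega(e^{-3\eta L})$.

**Navigation time.** Give each node or cell the weight $M^{-a}$, where $a\le J$ is the number of moves on its path from the root. One run of Split outputs at most $M^{b}$ cells that use exactly $b$ further moves. So the cells of a node have total weight at most $J+1$ times the weight of the node.

By Lemma 6(a), each cell has $O(e^{A^2\Lambda})$ visited children in expectation. The expected total weight of visited nodes is therefore $O(e^{A^2L})$, and their expected number is $O(M^Je^{A^2L})$. Each visited internal node costs $O(dM^{J+1})$. Navigation takes expected time $O(d\,e^{(A^2+2\eta)L})$.

**Scanning time.** Fix one of the $O(1)$ type sequences $\tau_1,\dots,\tau_T$, and write $t_l=t_{\tau_l}$. Let $W_l$ be the number of point copies in visited nodes of depth $l$ whose paths are labelled $\tau_1,\dots,\tau_l$.

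A copy counted by $W_{l-1}$ lands in exactly one cell. It contributes to $W_l$ only through that cell's bank of type $\tau_l$. That bank is independent of the earlier levels and of the splitting. We bound $\mathbb EW_T$ in two ways.

First, apply Lemma 6(b) to the non-exceptional copies, and Lemmas 6(a) and 7 to the exceptional ones. Since $h(t_l)^2\le C$, we get
$$\mathbb EW_l\le O\big(e^{\Lambda(A^2-h(t_l)^2+\eta)}\big)\,\mathbb EW_{l-1}.$$
As $W_0\le e^{sL}$,
$$\mathbb EW_T\le O(1)\exp\Big(L\Big(A^2+\eta+s-\frac1T\sum_lh(t_l)^2\Big)\Big).\tag{7}$$

Second, apply Lemma 6(c) to the copies of each point separately. This gives
$$\mathbb EW_T\le O(1)\,e^{A^2L}\sum_{p\in P}\exp\Big(-L\,\frac{(\|p-q\|^2-\bar x)_+}{\bar x}\cdot\frac1T\sum_lD(t_l)\Big).\tag{8}$$

Let $\bar t$ be the mean of $t_1,\dots,t_T$.

- If $\bar t\le t_0$, then $\frac1T\sum h(t_l)\ge h(\bar t)\ge h(t_0)\ge\sqrt s$. Hence $\frac1T\sum h(t_l)^2\ge s$, and (7) is $O(e^{(A^2+\eta)L})$.
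- If $\bar t\ge t_0$, then $\frac1T\sum D(t_l)\ge D(\bar t)\ge D(t_0)\ge\bar x$. Hence (8) is $O(e^{(A^2+3\eta)L}\Psi)$.

Summing over type sequences, scanning takes expected time $O(d\,e^{(A^2+3\eta)L}(1+\Psi))$.

Finally, take $O(e^{3\eta L})$ independent copies of the whole structure to raise the success probability to $1/2$. All exponents are within $6\eta$ of their targets. ∎

## 4. Proof of Lemma 5

Put $B=\sqrt{S-s}>0$ and $Q=1/(16S-3)$.

Suppose first that $B^2\le Q$. Take $\sigma=0$, choose $t_0>0$ with $\frac B2(1/t_0-t_0)\ge1$, and set $A=B/(1+t_0)^2$. Then $h(t_0)\ge1$ and $D(t_0)=B^2\ge1-s$, as required.

Otherwise set $A=\sqrt Q<B$, and normalize:
$$X=B/A,\qquad Y=\sqrt s/A,\qquad m=\sqrt{X^2+Y^2-1}=\sqrt{16S^2-3S-1},\qquad m_0=\sqrt{12}.$$
We have $m^2=12+29(S-1)+16(S-1)^2$ and $8m_0<29$. Therefore $m\ge m_0+4(S-1)$.

Define
$$\vartheta=\arcsin\frac X{\sqrt{m^2+1}}+\arcsin\frac1{\sqrt{m^2+1}},\qquad \gamma=\cos\vartheta,\qquad \nu=\sin\vartheta,\qquad t=\tan\frac\vartheta2 .$$
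The subtraction formulas give
$$X=m\nu-\gamma,\qquad Y=m\gamma+\nu.\tag{9}$$
Thus $h(t)=A(1+X\gamma)/\nu=AY=\sqrt s$, and we take $t_0=t$. Moreover $s+D(t)=Q\Phi$, where
$$\Phi=Y^2+(X+\sigma)\big(\sqrt{1-\sigma}+t\sqrt{1+\sigma}\big)^2 .$$
It suffices to find $\sigma$ with
$$\Phi\ge13+4(m-m_0),\tag{10}$$
because the right side is at least $16S-3=1/Q$. Note that $\gamma\ge-1/\sqrt{m^2+1}>-1/3$.

**Case 1: $|\gamma|\le1/3$.** Take $\sigma=\gamma$. Since $t^2=(1-\gamma)/(1+\gamma)$,
$$\Phi=(m\gamma+\nu)^2+4m\nu(1-\gamma)=(m\gamma-\nu)^2+4m\nu .$$
Let $\beta=4\gamma/(1+\nu)$. Then $|\beta|<0.7$ and $4(1-\nu)=\beta\gamma$. Completing the square,
$$\Phi-4m=(m\gamma-\nu-\beta/2)^2-\beta\nu-\beta^2/4>-0.83>13-4m_0 .$$

**Case 2: $\gamma>1/3$.** Take $\sigma=1/5$. Hold $\vartheta$ fixed, and regard $X$, $Y$ and $\Phi$ as functions of $m$ through (9). Using $\nu t=1-\gamma$,
$$\frac{\partial\Phi}{\partial m}=2m\gamma^2+\nu(2\gamma+0.8)+\tfrac{4\sqrt6}5(1-\gamma)+1.2\,t(1-\gamma).$$
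In this case $\nu\ge\sqrt2(1-\gamma)$ and $t=(1-\gamma)/\nu\ge1.06(1-\gamma)$. So for $m\ge m_0$ the derivative is at least
$$6.92\gamma^2+1.41(1-\gamma)(2\gamma+0.8)+1.95(1-\gamma)+1.27(1-\gamma)^2=5.37\gamma^2-2.798\gamma+4.348 .$$
This quadratic is increasing for $\gamma\ge1/3$ and equals $4.012$ at $\gamma=1/3$. Hence $\Phi-4m$ is increasing in $m$. It is enough to prove (10) after lowering $m$ until either $X=0$ or $m=m_0$.

If $X=0$, then $\Phi\ge Y^2=m^2+1\ge13+4(m-m_0)$.

If $m=m_0$, then $X\in[0,\sqrt{13}]$ and $Y^2=13-X^2$. Inequality (10) becomes $F(X)\ge0$, where
$$F(X)=2+\sqrt6\,t(X)-\frac{5X}{\sqrt{5X+1}},$$
$$t(X)=\tan\Big(\tfrac12\arcsin\tfrac X{\sqrt{13}}+\tfrac12\arcsin\tfrac1{\sqrt{13}}\Big)=\frac{X+1}{\sqrt{13-X^2}+\sqrt{12}}.$$
The function $t(X)$ is a composition of increasing convex functions. The subtracted term equals $\sqrt{5X+1}-1/\sqrt{5X+1}$, which is concave. So $F$ is convex. To within $10^{-4}$, its values are:

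| $X$ | $2.60$ | $2.65$ | $2.70$ | $2.75$ |
|---|---|---|---|---|
| $F(X)$ | $0.0046$ | $0.0030$ | $0.0030$ | $0.0046$ |

By convexity, the minimum of $F$ lies in $[2.60,2.75]$. On each of the three subintervals, $F$ lies above the extension of the secant over an adjacent subinterval. Therefore $F\ge0.0029-0.0018>0$. ∎

## 5. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** Suppose $Q^*(S)<Q'<Q_0(S)$, and take a planted instance with gap $G=1/(1-\alpha)$. Put $L=\ln(4n)/\alpha$, $\mu=e^{-L}$ and $\varepsilon=1/2$. Rescale so that $r^2=(1-\alpha)L$. Then $Gr^2=L$.

For each bit position, build a Gaussian KDE structure, with uniform weights, on the points whose index has that bit set. If this set contains the near point, its density at the query is at least $e^{-(1-\alpha)L}/n=4\mu$. Otherwise the density is at most $\mu$. The estimates in the two cases are at least $2\mu$ and at most $1.5\mu$. With $O(\log\log n)$ repetitions per bit, we recover the index of the near point.

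Up to an arbitrarily small slack, this structure has
$$\rho_u=\frac S\alpha-1=\frac{1-\alpha^2}{4\alpha^2}\ge2,\qquad \rho_q=\frac{Q'}\alpha<\frac{1-\alpha^2}4 .$$
These exponents violate (1), since
$$G\sqrt{\rho_q}+(G-1)\sqrt{\rho_u}<\frac{\sqrt{1-\alpha^2}}{1-\alpha}=\sqrt{2G-1}.$$

For the ratio, we compute
$$(16S-3)\,Q_0(S)=1-\tfrac34\alpha+2\alpha^2+\alpha^2\big(\tfrac34\alpha-3\alpha^2\big).$$
This tends to $1$ as $S\to\infty$, since then $\alpha\to0$. For $\alpha\le1/3$ the last bracket is at least $-1/12$. So the expression is at least
$$1-\tfrac34\alpha+\tfrac{23}{12}\alpha^2\ge1-\tfrac{27}{368}>\tfrac1{1.08}.\qquad∎$$

**Proof of Corollary 3.** Assume $y\ne0$. Apply Theorem 1 on the support of $y$, with $w=y/\|y\|_1$, $\mu=1/n$, $S=1.0708$ and $\delta=10^{-4}$. Then $Q<0.0708$.

Query all $n$ points, taking medians over $O(\log n)$ independent structures and aborting any run that exceeds the time bound. Multiply the estimates by $\|y\|_1$. With high probability, coordinate $i$ has error at most $\varepsilon\big((Ky)_i+\|y\|_1/n\big)$.

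Adding $\varepsilon\|y\|_1/n$ and dividing by $1-\varepsilon$ makes every error nonnegative, and increases the error bound by a constant factor. Since $K$ is nonnegative with unit diagonal, $\|y\|_1/\sqrt n\le\|y\|_2\le\|Ky\|_2$. The total error is thus $O(\varepsilon)\|Ky\|_2$, and we rescale $\varepsilon$. ∎
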